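\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Gabor frames, Lam\'e equations and modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Fuchsian equation of order $n$ on the torus $\C/\Lambda$ is attached to the Gabor system of the $n$-th Hermite function $h_n$ along a lattice $\Lambda$ of area $A<1$. The system fails to be a frame exactly when the equation has a solution of a prescribed bounded type.

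It follows that Gr\"ochenig's frame set conjecture for $h_n$, which is known to be false for $n \ge 2$, holds for every $n$ outside a discrete set: for each $c<1$ there are only finitely many exceptional rectangular lattices with $A \le c$.

For $n=2$ the equation is the Lam\'e equation of index $A/(1-A)$. As an application, the frame set of $h_2$ is determined completely. There are infinitely many exceptions, given by the zeros of explicit almost holomorphic modular forms.
\end{abstract}

\maketitle
\small
\tableofcontents
\normalsize
\setcounter{section}{-1}

\section{Introduction}

Let $\Lambda = \Z\omega_1+\Z\omega_2 \subset \C$ be a lattice of area $A=\im(\bar\omega_1\omega_2)>0$, and let $E=\C/\Lambda$. The \emph{Gabor system} $\G(g,\Lambda)$ of a window $g \in L^2(\R)$ consists of the functions
$$
g_\lambda(t)=e^{2\pi i\xi t}g(t-x), \qquad \lambda=x-i\xi\in\Lambda .
$$
It is a \emph{frame} if $\sum_\lambda|\langle\varphi,g_\lambda\rangle|^2\asymp\|\varphi\|^2$ on $L^2(\R)$. The \emph{frame set} $\mathfrak F(g)$ is the set of $(\alpha,\beta)\in\R_{>0}^2$ for which this holds with $\Lambda=\alpha\Z+i\beta\Z$. This paper concerns the problem of finding the frame sets of the Hermite functions
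$$
h_n(t)={\rm const}\cdot e^{\pi t^2}\frac{d^n}{dt^n}e^{-2\pi t^2}, \qquad \|h_n\|=1.
$$

The condition $A<1$ is necessary, by the density and Balian--Low theorems \cite{G1}, and we assume it throughout. For $n=0$ it is also sufficient \cite{Ly, SW}. For $n\ge1$ the two basic results are due to Gr\"ochenig--Lyubarskii \cite{GL} and Lyubarskii--Nes \cite{LN}: \smallskip

\emph{If $A<1/(n+1)$ then $\G(h_n,\Lambda)$ is a frame. If $n$ is odd and $\alpha\beta=p/(p+1)$ with $p\in\N$, then $(\alpha,\beta)\notin\mathfrak F(h_n)$.} \smallskip

Lyubarskii and Nes conjectured that there is no further obstruction for $h_1$, and Gr\"ochenig \cite{G3} extended the conjecture to all $h_n$. Counterexamples at particular points $(\alpha,\beta)$ were found by Lemvig \cite{Le} for $n\equiv2,3 \pmod 4$, and by Horst, Lemvig and Videb\ae k \cite{HLV} for the remaining $n\ge2$. Some further parts of $\mathfrak F(h_n)$ were obtained in \cite{FSZ}. These results leave open how far the conjecture is from the truth. We show that the error is a discrete set.

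\begin{theorem}\label{t:main}
For each $n\ge1$ there is a set $S_n$, having only finitely many points in $\{\alpha\beta\le c\}$ for every $c<1$, such that
$$
\mathfrak F(h_n)=
\begin{cases}
\{\alpha\beta<1\}\setminus S_n, & n \text{ even},\\[2pt]
\{\alpha\beta<1,\ \alpha\beta\ne\tfrac12,\tfrac23,\tfrac34,\dots\}\setminus S_n, & n\text{ odd}.
\end{cases}
$$
At every point of $S_n$ we have $\alpha\beta=p/q$ with $p,q\in\N$ and $q-p\le n$.
\end{theorem}

For $n=1$ this is the Lyubarskii--Nes conjecture. To our recollection, a proof of that case by a Wronskian argument was announced in 2026 by Faulhuber and Petersen. We have not been able to consult it, and we claim no priority for $n=1$. Counting zeros of Wronskians can also give the restriction $q-p\le n$ in general. The main new points are the finiteness assertion and the two theorems below.

The method is taken from the work of Lin and Wang \cite{LW}, following \cite{CLW}, on the mean field equation on $E$. There an analytic existence problem is read as a unitarity condition on the monodromy of a Lam\'e equation. Coincidences of monodromy are controlled by a tensor product of two equations. The answer is then recorded by inserting a non-holomorphic modular quantity into a polynomial found by elimination. Each of these steps turns out to have a counterpart for frames.

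We use the Weierstrass functions $\wp,\zeta,\sigma$ of $\Lambda$ as in \cite{WW}. By the Legendre relation, the quasi-periods of $\zeta$ have the form $\eta(\lambda)=\eta^*\lambda+\pi\bar\lambda/A$ for a constant $\eta^*$. For $\Lambda_\tau=\Z+\Z\tau$ with $\tau$ in the upper half plane $\HH$,
$$
\eta^*=\frac{\pi^2}{3}E_2^*(\tau),\qquad E_2^*(\tau)=E_2(\tau)-\frac{3}{\pi\im\tau},
$$
where $E_k$ is the normalized Eisenstein series. Put
$$
\theta(z)=e^{-\eta^*z^2/2}\sigma(z),\qquad \wp^*=-(\log\theta)''=\wp+\eta^*,\qquad \ell=\frac{A}{1-A}.
$$
We define a monic operator of order $n$ with elliptic coefficients by
\begin{equation}\label{e:Ln}
L_nw:=\p_t^n\Big[w(z+t)\exp\Big(-\sum_{j\ge2}\frac{\ell+(-\ell)^j}{j!}\,t^j\,\p_z^{j-2}\wp^*(z)\Big)\Big]_{t=0}.
\end{equation}
Thus $L_1=\p$, and
$$
L_2=\p^2-\ell(\ell+1)\wp^*,\qquad L_3=\p^3-3\ell(\ell+1)\wp^*\p+\ell(\ell^2-1)\wp'.
$$
A non-zero solution of $L_nw=0$ is called \emph{admissible} if $w=f/\theta^\ell$ with $f$ entire, and $|w|$ is bounded outside discs of a small fixed radius around the points of $\Lambda$.

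\begin{theorem}[cf.~Theorem \ref{t:tensor} and Corollary \ref{c:Ln}]\label{t:ode}
$\G(h_n,\Lambda)$ is a frame if and only if $L_nw=0$ has no admissible solution.
\end{theorem}

The proof, given in \S\ref{s:tensor}, consists in writing the tensor product $f(z_1)\theta(z_2)$ in two orthogonal coordinate systems. It applies to every finite linear combination of Hermite functions. In \S\ref{s:cusp} we study the monodromy of $L_n$ as the torus degenerates, and deduce Theorem \ref{t:main}.

For $n=2$ we meet the Lam\'e equation itself:
\begin{equation}\label{e:lame}
w''=(\ell(\ell+1)\wp+B^*)w,\qquad B^*=\ell(\ell+1)\eta^*.
\end{equation}
When $2\ell\in\N$, let $\mathcal H$ act on the polynomials of degree at most $2\ell$ by
\begin{equation}\label{e:H}
\begin{split}
\mathcal Hx^m&=(m-2\ell)(m-\ell+\tfrac12)x^{m+1}\\
&\qquad-\tfrac14g_2\,m(m-\ell-\tfrac12)x^{m-1}-\tfrac14g_3\,m(m-1)x^{m-2}.
\end{split}
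\end{equation}
Taking $\eta^*,g_2,g_3$ to be those of $\Lambda_\tau$, we set
$$
M_\ell(\tau):=\det(B^*-\mathcal H).
$$
This is a polynomial in $E_2^*,E_4,E_6$, homogeneous of weight $4\ell+2$.

\begin{theorem}[$=$ Corollary \ref{c:rect} $+$ Proposition \ref{p:count}]\label{t:h2}
Let $\alpha\beta<1$ and $\ell=\alpha\beta/(1-\alpha\beta)$. Then
$$
(\alpha,\beta)\notin\mathfrak F(h_2)\quad\Longleftrightarrow\quad 2\ell\in\N\ \text{ and }\ M_\ell(i\beta/\alpha)=0.
$$
For each $\ell$ the number of such points is finite. It is at least $2\ell-1$ if $\ell\in\N$, and at least $\ell+\frac12$ if $2\ell$ is an odd integer.
\end{theorem}

Theorem \ref{t:h2all} treats $h_2$ on all lattices. There a second kind of obstruction appears, governed by the pre-modular forms of \cite{LW}. For $n\ge3$ the points of $S_n$ are characterized by Theorem \ref{t:ode}, but we do not give closed equations for them.

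\section{The tensor product $f\otimes\theta$}\label{s:tensor}

In this section we prove Theorem \ref{t:ode}. We begin by recalling the translation of the frame property into function theory.

For $\rho>0$, let $\F_\rho$ be the space of entire functions $F$ for which the norm $\sup|F(z)|e^{-\rho|z|^2/2}$ is finite. The \emph{shifts of weight $\rho$} are
$$
T_cF(z)=e^{-\rho\bar cz-\rho|c|^2/2}F(z+c),\qquad c\in\C.
$$
They translate the function $|F|e^{-\rho|z|^2/2}$, so they are isometries of $\F_\rho$. Also
\begin{equation}\label{e:heis}
T_cT_d=e^{i\rho\im(\bar cd)}\,T_{c+d}.
\end{equation}

Fix a window $g=\sum_{j=0}^nc_jh_j$ with $c_n\ne0$, and let
$$
P(x)=\sum_{j=0}^n\bar c_j(\pi^jj!)^{-1/2}x^j.
$$

\begin{proposition}[\cite{G2}]\label{p:fock}
$\G(g,\Lambda)$ is a frame if and only if the space
$$
\mathcal K:=\{F\in\F_\pi\mid (P(\p)T_\lambda F)(0)=0\text{ for all }\lambda\in\Lambda\}
$$
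is zero.
\end{proposition}

Indeed, by \cite[Theorem 3.1]{G2}, a window in the modulation space $M^1$ generates a frame along a lattice if and only if no non-zero $\varphi\in M^\infty$ is orthogonal to all $g_\lambda$. The Bargmann transform (see \cite{G1}) identifies $M^\infty$ with $\F_\pi$ and $h_j$ with $(\pi^j/j!)^{1/2}z^j$. It identifies $g\mapsto g_\lambda$ with $T_{-\lambda}$ up to a phase. This gives the form stated above.

The function $\theta$ is the modified sigma function familiar in sampling theory (cf.~\cite{GL}). Let $\epsilon(\lambda)=1$ for $\lambda\in2\Lambda$ and $\epsilon(\lambda)=-1$ otherwise. The transformation law of $\sigma$ says that, in weight $\pi/A$,
\begin{equation}\label{e:theta}
T_\lambda\theta=\epsilon(\lambda)\theta,\qquad\lambda\in\Lambda.
\end{equation}
Hence $|\theta|e^{-\pi|z|^2/2A}$ is periodic and $\theta\in\F_{\pi/A}$. By \eqref{e:heis} and \eqref{e:theta}, the operators $\epsilon(\lambda)T_\lambda$ form a representation of $\Lambda$. \emph{Its only invariant entire functions are the multiples of $\theta$}, since the quotient of such a function by $\theta$ is elliptic with at most one simple pole.

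From now on put
$$
\rho=\frac{\pi}{1-A}=\frac{\pi\ell}{A},\qquad\gamma=\frac{\pi}{A(1-A)}.
$$
As in the classical proofs of theta addition formulas, we introduce center of mass and relative coordinates $(z,u)$ on $\C^2$:
$$
z_1=z+(1-A)u,\qquad z_2=z-Au.
$$
Then $u=z_1-z_2$, $z=Az_1+(1-A)z_2$, and
\begin{equation}\label{e:herm}
\rho|z_1|^2+\frac\pi A|z_2|^2=\gamma|z|^2+\pi|u|^2.
\end{equation}
Let $\langle\cdot,\cdot\rangle$ be this Hermitian form. The shift
$$
\Phi(\mathbf z)\mapsto e^{-\langle\mathbf z,\mathbf c\rangle-\langle\mathbf c,\mathbf c\rangle/2}\,\Phi(\mathbf z+\mathbf c),\qquad \mathbf c\in\C^2,
$$
factors into one-variable shifts in either coordinate system. Write $T_c[z_1]$, $T_c[z_2]$, $T_c[z]$, $T_c[u]$ for these factors, with the weights shown in \eqref{e:herm}. Taking $\mathbf c$ with $(z_1,z_2)=(0,\lambda)$ and $(\lambda,\lambda)$ respectively, we get
\begin{align}
T_\lambda[z_2]&=T_{(1-A)\lambda}[z]\,T_{-\lambda}[u],\label{e:split1}\\
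T_\lambda[z_1]\,T_\lambda[z_2]&=T_\lambda[z].\label{e:split2}
\end{align}

\begin{theorem}\label{t:tensor}
$\G(g,\Lambda)$ fails to be a frame if and only if the ordinary differential equation
\begin{equation}\label{e:ode}
P(\p_u)\big[f(z+(1-A)u)\,\theta(z-Au)\big]_{u=0}=0
\end{equation}
has a non-zero solution $f\in\F_\rho$.
\end{theorem}

\begin{proof}
Write $D\Phi=P(\p_u)\Phi|_{u=0}$. The operator $D$ commutes with the shifts in $z$.

Let $f\in\F_\rho$ be a non-zero solution and put $\Phi=f(z_1)\theta(z_2)$, so that $D\Phi=0$. By \eqref{e:theta} and \eqref{e:split1},
$$
T_\lambda[u]\Phi=\epsilon(\lambda)\,T_{(1-A)\lambda}[z]\Phi .
$$
Hence $DT_\lambda[u]\Phi=0$ for all $\lambda\in\Lambda$. By \eqref{e:herm}, for each fixed $z$ the function $u\mapsto\Phi(z,u)$ lies in $\F_\pi$, and therefore in $\mathcal K$. It is non-zero for some $z$. So $\mathcal K\ne0$.

Conversely, let $0\ne F\in\mathcal K$. For $c\in\C$ let $H_c(z)=e^{\gamma\bar cz-\gamma|c|^2/2}$, and form the average
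\begin{equation*}
\begin{split}
\Phi_c&:=\sum_{\lambda\in\Lambda}\epsilon(\lambda)\,T_\lambda[z_2]\big(H_c(z)F(u)\big)\\
&=\sum_{\lambda\in\Lambda}\epsilon(\lambda)\,(T_{(1-A)\lambda}H_c)(z)\,(T_{-\lambda}F)(u).
\end{split}
\end{equation*}
We have $|H_c(z)|e^{-\gamma|z|^2/2}=e^{-\gamma|z-c|^2/2}$. So the series converges absolutely and locally uniformly, and
\begin{equation}\label{e:growth}
|\Phi_c|\le Ce^{(\gamma|z|^2+\pi|u|^2)/2}.
\end{equation}
Since $F\in\mathcal K$, each term is killed by $D$, and thus $D\Phi_c=0$.

By construction $\Phi_c$ is invariant under all $\epsilon(\lambda)T_\lambda[z_2]$. Hence $\Phi_c=f(z_1)\theta(z_2)$ for an entire function $f$, which solves \eqref{e:ode}. Fixing $z_2\notin\Lambda$ in \eqref{e:growth} and using \eqref{e:herm}, we find $f\in\F_\rho$.

It remains to choose $c$ with $\Phi_c\ne0$. Put $\mu=(1-A)\lambda$ and evaluate at $z=c$:
$$
e^{-\gamma|c|^2/2}\,\Phi_c(c,u)=\sum_{\lambda\in\Lambda}\epsilon(\lambda)\,e^{-\gamma|\mu|^2/2}\,(T_{-\lambda}F)(u)\,e^{2i\gamma\im(\bar c\mu)}.
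$$
For fixed $u$ this is an absolutely convergent Fourier series in $c$ with constant term $F(u)$. So it does not vanish for all $(c,u)$. The theorem now follows from Proposition \ref{p:fock}.
\end{proof}

Let $\mathcal S$ be the space of solutions of \eqref{e:ode} in $\F_\rho$. The equation has order $n$, so $\dim\mathcal S\le n$. By \eqref{e:theta} and \eqref{e:split2}, $\mathcal S$ is invariant under $T_\lambda$ for $\lambda\in\Lambda$. Since $\rho A=\pi\ell$, \eqref{e:heis} gives
\begin{equation}\label{e:comm}
T_{\omega_1}T_{\omega_2}=e^{2\pi i\ell}\,T_{\omega_2}T_{\omega_1}\quad\text{on }\mathcal S.
\end{equation}

\begin{corollary}\label{c:arith}
$\G(g,\Lambda)$ is a frame if $A$ is irrational, or if $A=p/q$ in lowest terms with $q-p>n$.
\end{corollary}

\begin{proof}
Taking determinants in \eqref{e:comm}, we get $\ell\dim\mathcal S\in\Z$. So if $\mathcal S\ne0$, then $\ell$ is rational with denominator at most $n$. For $A=p/q$ in lowest terms, $\ell=p/(q-p)$ is in lowest terms too.
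\end{proof}

\begin{corollary}\label{c:Ln}
For $g=h_n$, the map $f\mapsto w=f/\theta^\ell$ identifies $\mathcal S\setminus\{0\}$ with the admissible solutions of $L_nw=0$.
\end{corollary}

\begin{proof}
With $t=(1-A)u$, equation \eqref{e:ode} becomes
\begin{equation}\label{e:hirota}
\p_t^n\big[f(z+t)\theta(z-\ell t)\big]_{t=0}=\sum_{j=0}^n\binom nj(-\ell)^j\,\theta^{(j)}f^{(n-j)}=0.
\end{equation}
Substitute $f=w\theta^\ell$ and expand $\ell\log\theta(z+t)+\log\theta(z-\ell t)$ in powers of $t$. The linear term cancels, and \eqref{e:hirota} turns into $\theta^{\ell+1}L_nw=0$.

Outside the discs around $\Lambda$ we have $|\theta|^\ell\asymp e^{\rho|z|^2/2}$. So there $|w|$ is bounded if and only if $|f|e^{-\rho|z|^2/2}$ is bounded. The latter bound extends uniformly over the discs, by the maximum principle applied to $T_\lambda f$.
\end{proof}

This proves Theorem \ref{t:ode}.

\begin{example}
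For $n=1$ we have $w'=0$, so $f$ is a multiple of $\theta^\ell$. This is entire exactly when $\ell\in\N$. Thus, for a lattice of any shape, $\G(h_1,\Lambda)$ is a frame if and only if $A<1$ and $A\ne p/(p+1)$ for all $p\in\N$.
\end{example}

\section{Monodromy of $L_n$ near the cusp}\label{s:cusp}

Once $\ell$ is fixed, the equation $L_nw=0$ and the notion of admissibility are unchanged by a similarity $z\mapsto cz$. We may therefore treat $\ell>0$ as an independent parameter and take $\Lambda=\Lambda_\tau$, with $\omega_1=1$, $\omega_2=\tau$ and $y=\im\tau$. The weight on $\mathcal S$ is now $\rho=\pi\ell/y$, and \eqref{e:comm} still holds.

Let $\mathcal N\subset\HH$ be the set of $\tau$ for which an admissible solution exists. It is invariant under ${\rm SL}(2,\Z)$. It describes the shapes of the lattices of area $\ell/(\ell+1)$ along which $h_n$ does not generate a frame.

\begin{theorem}\label{t:cusp}
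Suppose that $\ell\notin\N$ or that $n$ is even. Then $\mathcal N$ is contained in a set $\mathcal R\subset\HH$ with the following properties.
\begin{itemize}
\item[(1)] $\mathcal R$ is the common zero set of finitely many real analytic functions.
\item[(2)] $\mathcal R$ does not meet $\{|\re\tau|\le\frac12,\ \im\tau>y_0\}$ for some $y_0$.
\end{itemize}
\end{theorem}

Represent germs of solutions at $z_0=\frac12(1+\tau)$ by their Cauchy data in $\C^n$. Let $N_j(\tau)$ be the matrix of $w(z)\mapsto w(z+\omega_j)$, where $w$ is continued along the segment $[z_0,z_0+\omega_j]$. These matrices are real analytic in $\tau$, and they generate the monodromy group on $E\setminus\{0\}$. A common eigenvector of $N_1,N_2$ is the same as a \emph{Floquet solution}: a non-zero single-valued solution on $\C\setminus\Lambda$ with
$$
w(z+\omega_j)=\chi_jw(z),\qquad j=1,2.
$$

We use the classical expansion
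\begin{equation}\label{e:sin}
\wp^*(z)=\sum_{m\in\Z}\frac{\pi^2}{\sin^2\pi(z+m\tau)}-\frac\pi y .
\end{equation}
On the line $\im z=y/2$, the function $\wp^*+\pi/y$ and each of its derivatives are $O(e^{-\pi y})$. So $L_n\to\p^n$ on this line as $y\to\infty$. In particular
\begin{equation}\label{e:unip}
\text{all eigenvalues of $N_1$ tend to $1$ as $y\to\infty$.}
\end{equation}
For integral $\ell$ we need the next term, and also the size of $\chi_2$.

\begin{lemma}\label{l:floquet}
Let $n$ be even. Consider a sequence of $\tau$ with $|\re\tau|\le\frac12$ and $y\to\infty$, and for each of them a Floquet solution $w$. By \eqref{e:unip}, write $\chi_1=e^{i\kappa}$ with $\kappa\to0$. Then, along a subsequence,
$$
\sqrt y\,\kappa\to x,\qquad \frac{\log|\chi_2|}{\sqrt y}\to-x
$$
for some real number $x\ne0$.
\end{lemma}

\begin{proof}
The function $v=e^{-i\kappa z}w$ has period $1$ and is holomorphic for $0<\im z<y$. Normalize it so that $\max|v|=1$ on the union of the lines $\im z=1$ and $\im z=y-1$. Let $c_0$ be its constant Fourier coefficient in the strip, so $|c_0|\le 1$. Estimating the other coefficients on the two lines, we get
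\begin{equation}\label{e:strip}
|v(z)-c_0|\le C\big(e^{-2\pi\im z}+e^{-2\pi(y-\im z)}\big),\qquad 2\le\im z\le y-2.
\end{equation}

Both $v(z)$ and
\begin{equation}\label{e:vtau}
v(z+\tau)=\chi_2e^{-i\kappa\tau}v(z)
\end{equation}
are killed by $e^{-i\kappa z}L_ne^{i\kappa z}$. By \eqref{e:sin}, this operator converges, locally uniformly on $\C\setminus\Z$, to the operator $L^\infty$ given by \eqref{e:Ln} with $\pi^2/\sin^2\pi z$ in place of $\wp^*$.

By \eqref{e:strip} and Montel's theorem we may pass to a subsequence with
$$
c_0\to c,\qquad v(z)\to v^+(z)\ \ (\im z>2),\qquad v(z+\tau)\to v^-(z)\ \ (\im z<-2).
$$
Solutions of a linear equation depend continuously on its coefficients and on the Cauchy data. So both sequences converge locally uniformly on all of $\C\setminus\Z$. The limits $v^\pm$ are solutions of $L^\infty v=0$ of period $1$, and by the normalization they are not both zero. By \eqref{e:strip}, $v^\pm\to c$ as $\im z\to\pm\infty$.

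We claim that $c\ne0$. Otherwise a non-zero $v^\pm$ would have a leading term $be^{\pm2\pi imz}$ at $\pm i\infty$, with $b\ne0$ and $m\ge1$. The coefficients of $L^\infty-\p^n$ are $O(e^{-2\pi|\im z|})$, so the equation would give $(\pm2\pi im)^nb=0$. This is impossible.

Hence $v^+$ and $v^-$ are both non-zero. By \eqref{e:vtau}, the constants $\chi_2e^{-i\kappa\tau}$ then have a finite non-zero limit. Therefore
\begin{equation}\label{e:chi2}
\log|\chi_2|=-y\re\kappa+O(1).
\end{equation}

Finally we evaluate the equation at $z=iy/2$. By \eqref{e:strip}, $v-c_0$ and its derivatives are $O(e^{-\pi y})$ there. Put $\nu=(\pi\ell(\ell+1)/y)^{1/2}$. Since $c_0\to c\ne0$, we obtain from \eqref{e:Ln} and \eqref{e:sin}
$$
\p_t^n\big[e^{i\kappa t+\nu^2t^2/2}\big]_{t=0}=O(e^{-\pi y}).
$$
The left side is $(i\nu)^n{\rm He}_n(\kappa/\nu)$, where the Hermite polynomials are defined by $e^{Xs-s^2/2}=\sum{\rm He}_k(X)s^k/k!$. So ${\rm He}_n(\kappa/\nu)\to0$, and along a subsequence $\kappa/\nu$ tends to a root of ${\rm He}_n$. These roots are real, and they are non-zero because $n$ is even. This gives the first limit, and \eqref{e:chi2} gives the second.
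\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cusp}]
Suppose first that $\ell\notin\N$. Define $\mathcal R$ by
$$
\det\big(N_1\otimes N_1^{-1}-e^{2\pi i\ell}\big)=0.
$$
Property (1) is clear, and (2) follows from \eqref{e:unip}. Let $\tau\in\mathcal N$. By \eqref{e:comm}, $T_{\omega_1}$ has two eigenvalues on $\mathcal S$ with ratio $e^{2\pi i\ell}$. Fix a branch of $\theta^\ell$ on $0<\im z<y$. By \eqref{e:theta}, the map $f\mapsto f/\theta^\ell$ carries $T_{\omega_1}$ to a constant multiple of $N_1$. So $N_1$ has two eigenvalues with the same ratio, and $\tau\in\mathcal R$.

Now let $\ell\in\N$ and let $n$ be even. We use the tensor product of $L_n$ with its complex conjugate. Let $\mathcal R$ be the set of $\tau$ for which the system
\begin{equation}\label{e:pair}
N_j\mathbf v\otimes\overline{N_j}\,\mathbf v'=\mathbf v\otimes\mathbf v',\qquad j=1,2,
\end{equation}
has a solution with $\mathbf v,\mathbf v'\ne0$. These are bilinear equations on $\mathbb P^{n-1}\times\mathbb P^{n-1}$. By elimination theory, they are solvable exactly when finitely many polynomials in the entries of $N_j$ and $\overline{N_j}$ vanish. This proves (1).

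Let $\tau\in\mathcal N$. The commuting isometries $T_{\omega_1},T_{\omega_2}$ have a common eigenvector $f\in\mathcal S$. By \eqref{e:theta}, $w=f/\theta^\ell$ is a Floquet solution with $|\chi_1|=|\chi_2|=1$. Its Cauchy data $\mathbf v$ solve \eqref{e:pair} with $\mathbf v'=\bar{\mathbf v}$. So $\mathcal N\subset\mathcal R$.

For any $\tau\in\mathcal R$, \eqref{e:pair} says that $\mathbf v$ and $\overline{\mathbf v'}$ define Floquet solutions, with multipliers $\chi_j$ and $1/\bar\chi_j$ respectively. If (2) fails, we may apply Lemma \ref{l:floquet} to both along a common subsequence. Their exponents are $\kappa$ and $\bar\kappa$, so they have the same limit $x$. But their values of $\log|\chi_2|$ are opposite. Hence $x=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For odd $n$, the hyperbolas with $\ell\in\N$ lie outside $\mathfrak F(h_n)$ by \cite{LN}. For any $n$, let $S_n$ be the set of all remaining points of $\{\alpha\beta<1\}$ outside $\mathfrak F(h_n)$. By Corollary \ref{c:arith}, at a point of $S_n$ the number $\ell$ is rational with denominator $q-p\le n$. If $\alpha\beta\le c$ then $\ell\le c/(1-c)$, which leaves finitely many values of $\ell$.

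Fix one of them. The point $(\alpha,\beta)$ is determined by $y=\beta/\alpha$, and it lies in $S_n$ exactly when $iy\in\mathcal N$. By Theorem \ref{t:cusp}, such $y$ are zeros of a real analytic function on $(0,\infty)$ which does not vanish identically. They also satisfy $y\le y_0$, and $y\ge1/y_0$ by the symmetry $\tau\mapsto-1/\tau$. So there are finitely many of them.
\end{proof}

\begin{remark}
Theorem \ref{t:cusp} also shows that $\mathcal N$ has measure zero and is relatively compact modulo ${\rm SL}(2,\Z)$. Thus for even $n$ and \emph{every} $A<1$, almost all lattices of area $A$ give frames.
\end{remark}

\section{An explicit determination of $\mathfrak F(h_2)$}\label{s:h2}

Let $n=2$, and keep the normalization $\Lambda=\Lambda_\tau$. By Corollary \ref{c:arith} we may assume that $2\ell\in\N$. In terms of $f$, the Lam\'e equation \eqref{e:lame} reads
\begin{equation}\label{e:f2}
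\theta f''-2\ell\,\theta'f'+\ell^2\theta''f=0.
\end{equation}
This has the form of the generalized Tkachenko equation for point vortices. It is invariant under $z\mapsto-z$, and its exponents at the lattice points are $0$ and $2\ell+1$.

The first lemma rests on Halphen's substitution $x=\wp(z/2)$, which is the classical tool for half-integral $\ell$ \cite[\S23.7]{WW}.

\begin{lemma}\label{l:halphen}
$M_\ell(\tau)=0$ if and only if \eqref{e:f2} has a non-zero even entire solution with $T_{2\omega_j}f=f$ for $j=1,2$. Such a solution lies in $\mathcal S$.
\end{lemma}

\begin{proof}
The last assertion holds because $|f|e^{-\rho|z|^2/2}$ is then $2\Lambda$-periodic.

Since $4\ell$ is even, $\theta(z/2)^{4\ell}$ is an even entire function, and by \eqref{e:theta} it is fixed by $T_{2\omega_j}$. So the even entire functions fixed by both $T_{2\omega_j}$ are exactly
$$
f=\theta(z/2)^{4\ell}\,\phi(\wp(z/2)),\qquad\phi\in\C[x],\quad\deg\phi\le2\ell.
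$$
The duplication formula $\theta(z)=-\wp'(z/2)\theta(z/2)^4$ shows that $f/\theta^\ell$ is a constant multiple of $\wp'(z/2)^{-\ell}\phi(x)$. Put $Q(x)=4x^3-g_2x-g_3$, so that $\wp(z)=Q'(x)^2/(16Q(x))-2x$. Substituting in \eqref{e:lame}, we get
\begin{equation}\label{e:halphen}
\tfrac14Q\phi''-\tfrac14(\ell-\tfrac12)Q'\phi'+\ell(2\ell-1)x\phi=B^*\phi.
\end{equation}
The left side is $\mathcal H\phi$, with $\mathcal H$ as in \eqref{e:H}. The lemma follows.
\end{proof}

For $\ell\in\N$ we need the following results from \cite[Theorem 0.7]{CLW} and \cite[Theorem 0.3 and \S3]{LW}. Let $Z(z)=\zeta(z)-\eta^*z-\pi\bar z/y$ be the Hecke function. \smallskip

\emph{For every $B$, the equation $w''=(\ell(\ell+1)\wp+B)w$ has a solution
$$
w_a(z)=e^{z\sum\zeta(a_i)}\prod_{i=1}^\ell\frac{\sigma(z-a_i)}{\sigma(z)},\qquad B=B_a:=(2\ell-1)\sum_{i=1}^\ell\wp(a_i).
$$
Either $w_a$ is a Lam\'e function, with multipliers $\pm1$, or $w_a$ and $w_{-a}$ are independent. The points $a$ of the second kind form a curve $X_\ell\subset{\rm Sym}^\ell E$.}

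\emph{There is a pre-modular form $Z_\ell(\,\cdot\,;\tau)$ whose zeros in $E\setminus E[2]$ correspond bijectively, under $a\mapsto\sum a_i$, to the points $a\in X_\ell$ with $\sum Z(a_i)=0$. Such zeros exist if and only if $\triangle u+e^u=8\pi\ell\,\delta_0$ is solvable on $E$.}

\begin{theorem}\label{t:h2all}
Let $\Lambda$ be a lattice of area $A<1$ which is similar to $\Lambda_\tau$, and let $\ell=A/(1-A)$. Then $\G(h_2,\Lambda)$ fails to be a frame if and only if one of the following holds.
\begin{itemize}
\item[(i)] $2\ell\in\N$ and $M_\ell(\tau)=0$.
\item[(ii)] $\ell\in\N$, and $Z_\ell(\,\cdot\,;\tau)$ has a zero outside $E[2]$ whose associated point $a\in X_\ell$ satisfies $B_a=B^*$.
\end{itemize}
\end{theorem}

\begin{proof}
We must show that $\mathcal S\ne0$ is equivalent to (i) or (ii).

The multipliers of $w_a$ are $\chi_j=\exp(\omega_j\sum\zeta(a_i)-\eta(\omega_j)\sum a_i)$. From $\eta(\omega_j)=\eta^*\omega_j+\pi\bar\omega_j/y$ we get $\log|\chi_j|=\re(\omega_j\sum Z(a_i))$. Hence
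\begin{equation}\label{e:unit}
|\chi_1|=|\chi_2|=1\quad\Longleftrightarrow\quad\sum Z(a_i)=0.
\end{equation}
So in case (ii) the solution $w_a$ is admissible. In case (i), $\mathcal S\ne0$ by Lemma \ref{l:halphen}.

Conversely, let $\mathcal S\ne0$, so that $2\ell\in\N$. We first note that (i) holds as soon as some $f\in\mathcal S$ satisfies
\begin{equation}\label{e:enough}
f(0)\ne0,\qquad T_{2\omega_j}f=f,\quad j=1,2.
\end{equation}
Indeed, $z\mapsto-z$ conjugates $T_c$ to $T_c^{-1}$, so Lemma \ref{l:halphen} applies to $f(z)+f(-z)$.

Suppose that $2\ell$ is odd. By \eqref{e:comm}, $T_{\omega_1}$ and $T_{\omega_2}$ anticommute on $\mathcal S$. So $\dim\mathcal S=2$ and both have trace zero. By \eqref{e:f2}, the Wronskian of a basis of $\mathcal S$ is a multiple of $\theta^{2\ell}$. Applying $T_{\omega_j}$ to the basis applies the shift of weight $2\rho$ to its Wronskian. By \eqref{e:theta} this gives $\det T_{\omega_j}=(-1)^{2\ell}=-1$. Thus $T_{2\omega_j}=T_{\omega_j}^2=1$ on $\mathcal S$. Since $\mathcal S$ is the full solution space, it contains a solution with exponent $0$ at the origin. This gives \eqref{e:enough}.

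Suppose that $\ell\in\N$. As in \S\ref{s:cusp}, there is a Floquet solution $w=f/\theta^\ell$ with $f\in\mathcal S$ and $|\chi_1|=|\chi_2|=1$. We have $f(0)\ne0$. Otherwise $w$ would vanish to order $\ell+1$ at every lattice point, and would be a non-zero bounded entire function with zeros.

If $\chi_1,\chi_2\in\{\pm1\}$, then \eqref{e:enough} holds. If not, $w(z)$ and $w(-z)$ have different multipliers, so they are the only Floquet solutions up to scalars. The solution $w_a$ with $B_a=B^*$ is then proportional to one of them, and is not a Lam\'e function. So $a\in X_\ell$, and (ii) follows from \eqref{e:unit}.
\end{proof}

Chen and Lin \cite{CL} proved that $\triangle u+e^u=8\pi\ell\,\delta_0$ has no solution on a rectangular torus, for any $\ell\in\N$. So (ii) does not occur for $\tau=iy$, and we obtain

\begin{corollary}\label{c:rect}
A point with $\alpha\beta<1$ lies outside $\mathfrak F(h_2)$ if and only if $2\ell\in\N$ and $M_\ell(i\beta/\alpha)=0$.
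\end{corollary}

It remains to show that each of these hyperbolas does carry exceptional points.

\begin{proposition}\label{p:count}
The number of $y>0$ with $M_\ell(iy)=0$ is finite. It is at least $2\ell-1$ if $\ell\in\N$, and at least $\ell+\frac12$ if $2\ell$ is odd.
\end{proposition}

\begin{proof}
Finiteness follows from Corollary \ref{c:rect} and Theorem \ref{t:main}.

For $\tau=iy$ the roots of $Q$ are real, and $e=\wp(\frac12(1+iy))$ is the middle one. So $d:=\frac14Q'(e)=3e^2-\frac14g_2$ is negative. With $t=x-e$, the left side of \eqref{e:halphen} gives
\begin{equation*}
\begin{split}
\mathcal Ht^m&=(m-2\ell)(m-\ell+\tfrac12)\,t^{m+1}+e\big(3(m-\ell)^2-\ell(\ell+1)\big)\,t^m\\
&\qquad+d\,m(m-\ell-\tfrac12)\,t^{m-1}.
\end{split}
\end{equation*}
This is a real tridiagonal matrix. For $0\le m<2\ell$, the product of the two entries joining $m$ and $m+1$ is
$$
-d\,(2\ell-m)(m+1)(m-\ell+\tfrac12)^2 .
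$$
If $\ell\in\N$, all these products are positive, and we put $\mathcal H'=\mathcal H$. If $2\ell$ is odd, we let $\mathcal H'$ be the restriction of $\mathcal H$ to the invariant subspace of degree at most $\ell-\frac12$, where the products are again positive. In both cases $\mathcal H'$ is similar to a Jacobi matrix. So the eigenvalues of $\mathcal H'-B^*$ are real and simple, and in increasing order they are continuous functions of $y$.

As $y\to\infty$ we have $e\to-\pi^2/3$, $d\to0$ and $B^*\to\pi^2\ell(\ell+1)/3$. The matrix becomes triangular, and the eigenvalues tend to the numbers $-\pi^2(m-\ell)^2$. So for large $y$ all of them are negative, with at most one exception when $\ell\in\N$.

Since $\Lambda_{i/y}=(i/y)\Lambda_{iy}$, passing from $y$ to $1/y$ multiplies $e$ and $B^*$ by $-y^2$, and $d$ by $y^4$. It therefore multiplies the spectrum by $-y^2$. So for small $y$ all eigenvalues are positive, again with at most one exception when $\ell\in\N$.

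Thus all $\ell+\frac12$ eigenvalues change sign if $2\ell$ is odd, and the middle $2\ell-1$ do so if $\ell\in\N$. Being simple, they vanish at distinct values of $y$.
\end{proof}

This completes the proof of Theorem \ref{t:h2}.

\begin{example}
Write $X=E_2^*$, and recall that $g_2=\frac43\pi^4E_4$ and $g_3=\frac8{27}\pi^6E_6$. The first four equations $M_\ell=0$ are equivalent to the following.

(1) $\ell=\frac12$, $\alpha\beta=\frac13$: \quad $X=0$.

(2) $\ell=1$, $\alpha\beta=\frac12$: \quad $4X^3-3E_4X-E_6=0$.

(3) $\ell=\frac32$, $\alpha\beta=\frac35$: \quad $25X^2-16E_4=0$.

(4) $\ell=2$, $\alpha\beta=\frac23$: \quad $(X^2-E_4)(4X^3-3E_4X+E_6)=0$. \smallskip

Since $E_2^*(i)=E_6(i)=0$, the square lattice solves (1), (2) and (4). The first two of these points are among the counterexamples in \cite{Le}. Equation (3) has a solution $\tau=iy$ with $y$ very close to $15/\pi$. It gives the exceptional point $(\alpha,\beta)\approx(0.3545,\,1.6926)$.
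\end{example}

\begin{example}
Case (ii) of Theorem \ref{t:h2all} does occur on non-rectangular lattices. Take $\ell=1$, where $Z_1=Z$, together with $\tau=e^{\pi i/3}$ and $a=\frac13(1+\tau)$. The rotation of order $3$ fixes $a\in E$, and this forces $Z(a)=\wp(a)=\eta^*=0$. So $h_2$ does not generate a frame along the hexagonal lattice of area $\frac12$, although $M_1(\tau)=-\frac14g_3\ne0$.
\end{example}

\end{document}
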